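\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\sR}{\mathsf R}
\newcommand{\eps}{\epsilon}

\begin{document}

\begin{center}
{\LARGE\bf Large-distance asymptotics of the two-point function\\[2mm]
in the $SU(N)$-invariant Heisenberg chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the large-distance law that field theory predicts for the ground state two-point function of the antiferromagnetic $SU(N)$-invariant Heisenberg chain. For every $N\ge2$ this function behaves as $A\cos(2\pi r/N)(\ln r)^{2/N^2}r^{-2+2/N}$ with $A>0$. The autocorrelation function in imaginary time has the same exponents and the same amplitude. The proof needs no formula for scalar products of Bethe vectors. We construct vertex operators for the infinite chain and control the low-energy spectral weight by difference equations in the spectral parameter.
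\end{abstract}

\section{Introduction}

Scalar products of Bethe vectors are studied in order to compute correlation functions, and in particular their decay at large distances. In rank one the starting point is Slavnov's determinant \cite{Sla89}. It leads to multiple integrals \cite{KMT00} and to a derivation of critical exponents from form factor series \cite{KKMST11}.

In higher rank already the first step is difficult. Belliard, Pakuliak, Ragoucy and Slavnov \cite{BPRS12} wrote the highest coefficient of Reshetikhin's formula \cite{Res86} as sums over partitions and as multiple integrals, and conjectured that it is not a single determinant. Determinants were later found for $SU(3)$ form factors \cite{PRS14} and, by separation of variables, for a class of operators in any rank \cite{GPR22}. Kozlowski and Ragoucy \cite{KR16} derived critical exponents of multi-species models from hypotheses on the large-volume behavior of form factors. Functional equations have given the correlation functions of the $SU(3)$ chain on up to three sites \cite{RK18,BHN18}.

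The basic model of this kind is the chain with Hamiltonian $\sum_jP_{j,j+1}$, where $P$ permutes two copies of $\mathbb C^N$ \cite{Sut75}. Its continuum limit is expected to be the level one Wess--Zumino--Witten model with a marginal perturbation \cite{Aff88}. This predicts a two-point function that oscillates with period $N$ and decays as
\[
(\ln r)^{2/N^2}\,r^{-2+2/N},
\]
see \cite{AGSZ89,GS89} for $N=2$ and \cite{IK97} for higher rank. Rigorous results are much weaker. Affleck and Lieb excluded a unique gapped ground state \cite{AL86}. For $N=2$ we refer to \cite{Koz18} for the condensation of Bethe roots and to \cite{Rya26} for a recent account of the critical XXZ chain. We know of no published proof of the predicted law for any $N$. In the present paper we prove it for all $N$, as an asymptotic formula with a positive amplitude. We do not compute the amplitude in closed form.

Our tools come from several sources. Vertex operators and their relations were introduced for lattice models by the Kyoto school \cite{JM95} and were extended conjecturally to the gapless regime in \cite{JM96}. The normalization of the $R$-matrix is that of the inversion relation method \cite{Bax82}, and shifts of the spectral parameter are the lattice boosts of \cite{Tha86}. The link between $R$-matrices and Cuntz algebras is studied in \cite{CL21}. The argument has two new steps. First, we obtain the vertex operators as bounded operators from the mean ergodic theorem. Second, we solve their difference equations on the low-energy spectral subspaces of the transfer matrix. The exponents then come from the growth of one explicit function.

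Section~\ref{S-def} fixes the notations, and Section~\ref{S-res} states the results. The vertex operators are constructed in Section~\ref{S-VO} and the transfer matrices are studied in Section~\ref{S-TM}. Upper bounds for the low-energy weight are proved in Section~\ref{S-up} and its exact asymptotics in Section~\ref{S-lim}. Section~\ref{S-fin} completes the proof of the main theorem. Appendix~\ref{A-fun} collects properties of the special functions. Appendix~\ref{A-en} treats the ground state energy, which is the only place where the Bethe ansatz is used.

\section{Definitions and notations\label{S-def}}

Let $N\ge2$, and let $\mathfrak A$ be the quasi-local algebra of the chain with a copy of $\mathbb C^N$ at every site of $\mathbb Z$. We write $e^{(j)}_{ab}$ for the matrix units at the site $j$, $\tau$ for the shift $j\mapsto j+1$, and $P_j=P_{j,j+1}$.

By a \emph{ground state} we mean a translation-invariant state $\omega$ that minimizes $\omega(P_1)$. These are exactly the translation-invariant ground states in the algebraic sense \cite[Section~6.2.7]{BR}. They include all limit points of translation-averaged ground states of finite chains. Every ground state is an average of ergodic (extremal) ones.

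Let $(\mathcal H,\Omega)$ be the GNS representation of $\omega$. It carries the translation $U$ and the Hamiltonian $H$, with $U\Omega=\Omega$ and $H\Omega=0$. Let $\xi$ be the collection of the $N^2$ vectors $(e^{(1)}_{ab}-\delta_{ab}/N)\Omega$. Scalar products and squared norms of such collections are summed over the indices. We study
\begin{equation}
C(r)=\omega(P_{0,r})-\frac1N=\langle\xi,U^r\xi\rangle,\qquad D(t)=\langle\xi,e^{-tH}\xi\rangle .
\end{equation}

Let $\cM$ be the von Neumann algebra generated by the sites $j\ge1$. A $\tau$-invariant element of $\cM$ commutes with $\mathfrak A$ and $U$. Hence, if $\omega$ is ergodic,
\begin{equation}\label{erg}
X\in\cM,\quad \tau(X)=X\qquad\Longrightarrow\qquad X\in\mathbb C .
\end{equation}

A \emph{Cuntz family} is a set of operators with $s_a^*s_b=\delta_{ab}$ and $\sum_as_as_a^*=1$, where $a,b=1,\dots,N$. We adjoin to $\cM$ a Cuntz family such that
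\[
s_aXs_b^*=e^{(1)}_{ab}\,\tau(X),\qquad X\in\cM .
\]
This is possible because the isomorphism $\mathrm{End}(\mathbb C^N)\otimes\cM\cong\cM$ is spatial in a representation of infinite multiplicity. Multiplying the $s_a$ by a bilateral shift, we get a graded algebra $\cF=\bigoplus_d\cF_d$ with $\deg s_a=1$ and $\cF_0=\cM$. We extend $\omega$ by zero to $d\ne0$. Its GNS space is $\cK=\bigoplus_d\cK_d$, where $\cK_0$ is the closure of $\cM\Omega$. The algebra $\cF$ acts faithfully on $\cK$, since a central element of $\cM$ commutes with $\mathfrak A$ and so annihilates $\Omega$ only if it is zero.

Throughout the paper
\[
p=\frac{2\pi}N,\qquad h=\frac{N-1}{2N},\qquad S=\{u:-N/2\le\Re u\le0\},\qquad S'=S-N/2 .
\]
We call $\Im u$ the \emph{height} of $u$. We use three special functions,
\begin{gather}
\kappa(u)=N\,\frac{\Gamma\bigl(1-\frac uN\bigr)\Gamma\bigl(1+\frac{1+u}N\bigr)}{\Gamma\bigl(1+\frac uN\bigr)\Gamma\bigl(\frac{1-u}N\bigr)},\qquad
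\eta(u)=g(u)\,\frac{\sin(\pi u/N)}{\pi u/N},\\
g(u)=\exp\int_0^\infty\frac{(e^{-k}-e^{-Nk})(\cosh ku-1)}{2k\sinh^2(Nk/2)}\,dk ,\label{gdef}
\end{gather}
and the number $e_0=\kappa'(0)$. Let $Q$ be the partial transpose of $P$, so that $Q^2=NQ$. The $R$-matrices are
\begin{equation}
\sR(u)=\frac{u+P}{\kappa(u)},\qquad \sR^t(u)=\frac{u+Q}{\kappa(u)},\qquad \bar\sR(u)=\sR^t(-u-N/2).
\end{equation}
By \eqref{kap}, $\sR(u)\sR(-u)=\bar\sR(u)\bar\sR(-u)=1$, and $\sR(u)$, $\bar\sR(u)$ are unitary for imaginary $u$.

A product of operators with omitted indices stands for the tensor of all its components. Each operator keeps its own copy of $\mathbb C^N$ when the factors are reordered, and the $R$-matrices act on these copies. The letters $c$, $C$ denote positive constants.

\section{Main results\label{S-res}}

\subsection{Asymptotics of the correlation functions}

\begin{thm}\label{main}
Let $N\ge2$ and let $\omega$ be a ground state. There is a constant $A>0$ such that
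\begin{align}
C(r)&=\frac{(\ln r)^{2/N^2}}{r^{2-2/N}}\Bigl(A\cos\frac{2\pi r}N+o(1)\Bigr),&& r\to\infty,\label{mainC}\\
D(t)&=\frac{(\ln t)^{2/N^2}}{(2\pi t/N)^{2-2/N}}\bigl(A+o(1)\bigr),&& t\to\infty.\label{mainD}
\end{align}
\end{thm}

For the $SU(3)$ chain the leading term of $C(r)$ is $A\cos(2\pi r/3)(\ln r)^{2/9}r^{-4/3}$. For the spin $1/2$ chain it is $A(-1)^r\sqrt{\ln r}/r$. Comparison of \eqref{mainC} and \eqref{mainD} shows that space and imaginary time are related by the velocity $2\pi/N$.

The theorem rests on three propositions. From now until the end of Section~\ref{S-fin}, $\omega$ is an ergodic ground state.

\subsection{Vertex operators}

\begin{prop}\label{P-VO}
There exist operators $\Phi_a(u)\in\cF_1$, $\Psi_a(u)\in\cF_{-1}$ for $u\in S$, and operators $\tilde\Phi_a(u)$, $\tilde\Psi_a(u)$ on $\cK$ for $u\in S'$. They are uniformly bounded, holomorphic inside the strips, $*$-strongly continuous up to the boundary, and have the following properties.
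\begin{itemize}
\item[(i)] $\Phi_a(u)^*=\Psi_a(-\bar u-N/2)$ and $\tilde\Phi_a(u)^*=\tilde\Psi_a(-\bar u-3N/2)$. For imaginary $u$ both $\Phi(u)$ and $\Psi(u)$ are Cuntz families, and $\Phi_a(0)=s_a$.
\item[(ii)] Wherever the matrices are regular,
\[
\Phi(u)\Phi(v)=\sR(u-v)\Phi(v)\Phi(u),\qquad \Phi(u)\Psi(v)=\bar\sR(u-v)\Psi(v)\Phi(u).
\]
The same holds with $\Phi$ and $\Psi$ interchanged.
\item[(iii)] $\tilde\Phi$ and $\tilde\Psi$ commute with $\cF$. For imaginary $u$,
\[
\tilde\Phi(u-N/2)\Omega=\Phi(u-N/2)\Omega,\qquad \langle\Omega|\tilde\Phi(u-N)=\langle\Omega|\Phi(u),
\]
and likewise for $\Psi$.
\item[(iv)] A unitary group on $\cK$ fixes $\Omega$, and its adjoint action $\sigma_\lambda$ (the boost) shifts the arguments of all these operators by $i\lambda$.
\end{itemize}
\end{prop}

We call $\Phi(u)$, $\Psi(u)$ \emph{letters} and their products \emph{words}. By (iii), the vector $X\Phi(u)\Omega$ with $X\in\cF$ continues holomorphically from $S$ to $S'$ as $\tilde\Phi(u)X\Omega$. We keep the notation $X\Phi(u)\Omega$ for the continuation, and similarly for $\Psi$.

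\subsection{Transfer matrices and the low-energy weight}

For $u\in S$ define
\begin{equation}
\cT(u)=\sum_a\Phi_a(u)\tilde\Psi_a(u-N/2),\qquad \bar\cT(u)=\sum_a\Psi_a(u)\tilde\Phi_a(u-N/2).
\end{equation}

\begin{prop}\label{P-TM}
\begin{itemize}
\item[(i)] These operators commute and are unitary on the boundary of $S$. They satisfy $\cT(u)^*=\bar\cT(-\bar u-N/2)$, and $\cT(0)=U$ on $\cK_0$. For imaginary $u$,
\begin{equation}\label{twist}
\cT(u)^*\Phi(u)=\tilde\Phi(u-N),\qquad \bar\cT(u)^*\Psi(u)=\tilde\Psi(u-N).
\end{equation}
\item[(ii)] There is a spectral measure $\Pi$ with $\cT(u)=\int B(u)\,\Pi(dB)$. It is carried by the functions
\begin{equation}\label{Bform}
B(u)=z\exp\bigl(ia_+e^{-ipu}-ia_-e^{ipu}\bigr)\prod_jz_j\frac{\sin\frac\pi N(u-u_j)}{\sin\frac\pi N(u+\bar u_j)},\qquad u_j=-\beta_j+i\lambda_j,
\end{equation}
where $|z|=|z_j|=1$, $a_\pm\ge0$ and $1/4\le\beta_j\le N/2-1/4$. The operator $\bar\cT(u)$ acts as $\bar B(u)=1/B(u-N/2)$.
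\item[(iii)] On $\cK_0$ we have $\prod_{j=1}^NB(u-j)=1$ almost everywhere. The spectral measure of $H$ in $\xi$ is that of the function $B'(0)/B(0)$.
\end{itemize}
\end{prop}

Put $E(B)=-\ln|B(-N/4)|$. We shall see that on $\cK_0$, for small $E$, the number $B(0)$ is close to $e^{ipk}$ for some $k\in\mathbb Z/N\mathbb Z$. We call $k$ the \emph{index} of $B$. For large $\Lambda$ let $\Pi_k(\Lambda)$ be the spectral projection in $\cK_0$ onto the functions of index $k$ with $E\le\eps$. Here and below $\eps=e^{-p\Lambda}$.

\begin{prop}\label{P-W}
For $k=\pm1$ there is $A_k>0$ such that, as $\eps\to0$,
\[
\|\Pi_k(\Lambda)\xi\|^2\sim A_k\,\eps^{2-2/N}|\ln\eps|^{2/N^2}.
\]
For all other $k$ we have $\|\Pi_k(\Lambda)\xi\|^2=O(\eps^{2-\delta})$ for every $\delta>0$.
\end{prop}

\section{Proof of the existence of vertex operators\label{S-VO}}

In this section we prove Proposition~\ref{P-VO}. Until the boosts are constructed, identities on the boundary of $S$ are meant almost everywhere, unless continuity has been shown.

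\subsection{Finite products of $R$-matrices}

Put $\check R_j(u)=(1+uP_j)/\kappa(u)$ and $M_n(u)=\check R_n(u)\cdots\check R_1(u)$. To $X\in\cM$ we attach the column $\vec X$ with the $N^2$ entries $X_{ab}=s_a^*Xs_b$. Thus $X=\sum e^{(1)}_{ab}\tau(X_{ab})$, and $\vec1=(\delta_{ab})$. Let $\mathsf S_j$ permute the first index with the site $j$, that is, $(\mathsf S_j\vec X)_{ab}=\sum_ce^{(j)}_{ca}X_{cb}$. Put $\cL_j(u)=\sR^t(u)\mathsf S_j$. Multiplying out, we find
\begin{equation}\label{col}
Y=\tau(X)\check R_1(u)\quad\Longleftrightarrow\quad \vec Y=\cL_1(u)\,\tau(\vec X).
\end{equation}
Hence $\vec M_n=\cL_1\cdots\cL_n\vec1$.

For $\Re u=0$ the operator $M_n$ is unitary. For $\Re u=-N/2$ the operators $\cL_j$ are unitary, so $\sum(M_n)_{ab}^*(M_n)_{ab}=N$ and $\|M_n\|\le N$. The three lines theorem gives
\begin{equation}
\|M_n(u)\|\le N^{-2\Re u/N},\qquad u\in S .
\end{equation}

For any translation-invariant state the function $f_n(u)=N^{2u/N}\omega(M_n(u))$ is therefore bounded by one in $S$. Moreover, $f_n(0)=1$ and
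\[
f_n'(0)=n\bigl(\omega(P_1)-e_0\bigr)+\tfrac2N\ln N .
\]
This derivative must be non-negative, whence $\omega(P_1)\ge e_0$. Appendix~\ref{A-en} shows that $e_0$ is attained. So in a ground state $f_n'(0)$ does not depend on $n$, and Julia's lemma gives
\begin{equation}\label{julia}
|1-f_n(u)|\le C|u|\qquad\text{for small negative $u$, uniformly in $n$.}
\end{equation}

\subsection{Infinite products}

We have $M_n=U^n\mathsf K^n$ with $\mathsf K=U^{-1}\check R_1(u)$, so the powers of $\mathsf K$ are bounded. If $X$ is local and supported on the sites $j\le k$, then
\[
\langle\Omega|XM_n=\langle\Omega|\mathsf K^{n-k}U^{-k}XM_k .
\]
By the mean ergodic theorem, the Ces\`aro means of $M_n(u)$ converge weakly for every $u\in S$. The limit $\Theta(u)\in\cM$ satisfies
\begin{equation}\label{coc}
\Theta(u)=\tau(\Theta(u))\,\check R_1(u).
\end{equation}
The Poisson formula passes to the limit by dominated convergence. Hence $\Theta$ is bounded and holomorphic inside $S$, and its boundary values agree almost everywhere with the limits taken on the boundary.

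The reflection $j\mapsto2-j$ turns $M_n$ into $M^L_n=\check R_{1-n}\cdots\check R_0$. In the same way these products define an operator $\Theta^L(u)$, which commutes with $\tau(\cM)$.

We now use the fact that a unitary operator and its inverse have the same Ces\`aro limit, namely the orthogonal projection onto the fixed vectors. For $\Re u=0$ the operator $\mathsf K$ is unitary and $\langle\Omega|\mathsf K^{-n}=\langle\Omega|M_n^L(-u)$. Thus
\begin{equation}\label{G1}
\langle\Omega|\Theta(u)=\langle\Omega|\Theta^L(-u),\qquad \Re u=0 .
\end{equation}

For $\Re u=-N/2$ the operator $\cL_1U$ is unitary and $\vec M_n\Omega=(\cL_1U)^n\vec1\,\Omega$. Here $\bar u=-u-N$, and
\[
\cL_j(u)^{-1}=\mathsf S_j\sR^t(\bar u),\qquad \sR^t(\bar u)\vec1=\frac{\kappa(u)}{u+N}\vec1 .
\]
Therefore
\[
U(\cL_1U)^{-n}\vec1\,\Omega=\frac{\kappa(u)}{u+N}\,\mathsf S_1\cL_0(\bar u)\cdots\cL_{2-n}(\bar u)\vec1\,\Omega .
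\]
By the reflected form of \eqref{col}, the entries of $\mathsf S_1\cL_0\cdots\cL_{2-n}\vec1$ are $M^L_{n-1}e^{(1)}_{ba}$. We obtain
\begin{equation}\label{G2}
U\,\Theta_{ab}(u)\Omega=\frac{\kappa(u)}{u+N}\,\Theta^L(-u-N)\,e^{(1)}_{ba}\Omega,\qquad \Re u=-N/2 .
\end{equation}

\begin{lemma}\label{L-f}
We have $\omega(\Theta(u))=g(u)^2$. The operator $\theta(u)=\Theta(u)/g(u)$ is uniformly bounded in $S$. It extends $*$-strongly continuously to the imaginary points with $|u|<1/3$. It is unitary there, and $\theta(0)=1$.
\end{lemma}

\begin{proof}
By \eqref{G1}, $f(u)=\omega(\Theta(u))$ continues to $0<\Re u<N/2$ as $\omega(\Theta^L(-u))$. Equations \eqref{col} and \eqref{coc} give $\sum_a\Theta_{aa}=\frac{u+N}{\kappa(u)}\Theta$. Hence \eqref{G2} yields
\[
f(u+N)=\Bigl(\frac{u+N}{\kappa(u)}\Bigr)^2f(u),\qquad \Re u=-N/2 .
\]
By \eqref{geq} and \eqref{gas}, $f/g^2$ is entire, $N$-periodic and $O(e^{2hp|\Im u|})$. Since $2h<1$, it is constant. By \eqref{julia} the constant is not zero.

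Equation \eqref{G1} also continues $\langle\Omega|\Theta(u)$ across the imaginary axis. For $X$ as above we have $\langle\Omega|X\Theta=\langle\Omega|\Theta\,U^{-k}XM_k$. So, after a change on a null set, $\Theta(u)^*$ is strongly continuous up to this axis, and \eqref{coc} holds at all its points. On the axis $\Theta\Theta^*$ is $\tau$-invariant, hence scalar by \eqref{erg}. The scalar is $\|\Theta^*\Omega\|^2=f(u)$, because $\Theta^*\Omega$ is an orthogonal projection of $\Omega$. The operator $\Theta(0)$ is itself $\tau$-invariant, so it equals $f(0)$ and $|f(0)|^2=f(0)$. Thus $f=g^2$ and $\Theta(0)=1$.

For $\Re u=-N/2$ the same reasoning applies to $\vec\Theta$. The operator $\sum\Theta_{ab}^*\Theta_{ab}$ is the scalar $\sum_a\omega(\Theta_{aa})=g(u+N)g(u)=|g(u)|^2$, that is,
\begin{equation}\label{norm2}
\sum_bs_b^*\theta(u)^*\theta(u)s_b=1,\qquad \Re u=-N/2 .
\end{equation}
By the Phragm\'en--Lindel\"of theorem, $\|\theta(u)s_b\|\le1$ throughout $S$.

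Let $X\in\cM$ be local, and let $X_n=M_nXM_n^{-1}-M_{n-1}XM_{n-1}^{-1}$. For large $n$ we have $X_{n+1}=\check R_{n+1}X_n\check R_{n+1}^{-1}-X_n$, whence $\|X_{n+1}\|\le\frac{2|u|}{1-|u|}\|X_n\|$. Thus the limit
\begin{equation}\label{gam}
\gamma_u(X)=\lim_{n\to\infty}M_n(u)XM_n(u)^{-1}
\end{equation}
exists in norm and is holomorphic for $|u|<1/3$. Since $\Theta=\tau^n(\Theta)M_n$, we get $\Theta X=\gamma_u(X)\Theta$.

For imaginary $u$ with $|u|<1/3$ it follows that $\Theta^*\Theta$ commutes with $\cM$. By \eqref{coc} it is then $\tau$-invariant, hence scalar. So $\theta(u)$ is unitary. Finally, the operators $\theta(u)s_b$ are contractions and are isometries at these points. Their weak continuity therefore implies strong continuity.
\end{proof}

We define $\Phi_a(u)=\theta(u)s_a$ and $\Psi_a(u)=\Phi_a(-\bar u-N/2)^*$.

\subsection{Exchange relations}

Fix a small imaginary $v\ne0$ and put
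\[
Y_1(u)=\theta(u)\,\tau(\theta(v)),\qquad Y_2(u)=\theta(v)\,\tau(\theta(u))\,\check R_1(u-v).
\]
By \eqref{coc} and the Yang--Baxter equation, both operators satisfy $Y=\tau(Y)\check R_1(u)\check R_2(v)$. For small imaginary $u$ they are unitary. Then $Y_1Y_2^*$ is $\tau$-invariant, and $Y_1=\chi Y_2$ with $|\chi|=1$. The $2\times2$ determinants formed from matrix elements of $Y_1$ and $Y_2$ vanish on a boundary segment, hence identically. So $Y_1=\chi Y_2$ inside $S$, with a meromorphic function $\chi(u)$.

Iterating this relation with $W_n=\theta(v)\tau(\theta(v))\cdots\tau^{n-1}(\theta(v))$, we get
\[
\theta(u)\,\tau(W_n)=\chi^n\,W_n\,\tau^n(\theta(u))\,M_n(u-v).
\]
Since $\theta(u)\ne0$, this gives $1\le N|\chi|^n$ for all $n$. Thus $1/\chi$ is bounded by one in $S$ and is unimodular on a boundary segment. Unless it is constant, its argument is strictly monotone on this segment. But $\chi=1$ at $u=0$ and at $u=v$, and by continuity $\chi$ stays near $1$ in between when $v$ is small. Therefore $\chi=1$.

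Multiplying $Y_1=Y_2$ by $s_as_b$ on the right gives
\[
\kappa(u-v)\Phi_a(u)\Phi_b(v)=\Phi_a(v)\Phi_b(u)+(u-v)\Phi_b(v)\Phi_a(u).
\]
Next we multiply by $\Phi_c(v)^*$ on the left and by $\Phi_b(v)^*$ on the right, and sum over $b$:
\[
\kappa(u-v)\Phi_c(v)^*\Phi_a(u)=(u-v)\Phi_a(u)\Phi_c(v)^*+\delta_{ac}\sum_b\Phi_b(u)\Phi_b(v)^* .
\]
Here $\Phi_c(v)^*=\Psi_c(v-N/2)$. Continuation in $v$ and taking adjoints prove (ii) inside $S$.

\subsection{The operators $\tilde\Phi$, $\tilde\Psi$ and the boosts}

The reflected state is also an ergodic ground state, so $\theta^L=\Theta^L/g$ is bounded in $S$. For $u\in S'$ define on $\cK_{-1}$
\[
\tilde\Phi_b(u)=U^{-1}\theta^L(-u-N)\,s_b .
\]
Write $X\in\cF_{-1}$ as $\sum_aX_as_a^*$ with $X_a\in\cM$. Then $s_bX=\sum_ae^{(1)}_{ba}\tau(X_a)$. For $\Re u=-N/2$, equations \eqref{G2} and \eqref{geq} give
\[
\tilde\Phi_b(u)X\Omega=\sum_aX_a\theta_{ab}(u)\Omega=X\Phi_b(u)\Omega .
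\]
We extend $\tilde\Phi_b$ to the other degrees by conjugation with the isometries $s_a$, which preserves the bound. For $\Re u=-N/2$ the result is right multiplication by $\Phi_b(u)$. So it preserves $\cK$ and commutes with $\cF$, and by analyticity the same is true in all of $S'$. The second relation in (iii) is \eqref{G1}. We define $\tilde\Psi$ by the formula in (i). Its two relations in (iii) are the adjoints of those for $\tilde\Phi$.

Consider a word whose arguments satisfy $0>\Re x_1>\dots>\Re x_n>-N/2$. Shift all the arguments by $u$, and let $\Re u$ decrease from $0$ to $-N$. By (iii), each letter in turn reaches the line $\Re x=-N/2$ next to $\Omega$ and continues as its tilde version. Later each of them reaches $\Re x=-N$ next to $\langle\Omega|$ and continues as an ordinary letter with argument $x+N$. At the end we recover the original word. So its expectation value is a bounded entire $N$-periodic function of $u$, hence a constant.

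By continuation, $\omega$ is invariant under a common imaginary shift for all words with arguments inside $S$. These words applied to $\Omega$ span a dense subspace of $\cK$, by Lemma~\ref{L-f}. This gives the unitary group in (iv).

The $*$-strong boundary values of our operators exist almost everywhere. By (iv) they exist everywhere and are continuous, and all the identities extend to the whole boundary. In particular, $\Phi(u)$ is a Cuntz family for every imaginary $u$. For such $u$, \eqref{norm2} says that $\sum_b\Psi_b(u)\Psi_b(u)^*=1$. Since $\bar\sR(-N/2)=Q$, relation (ii) then gives
\[
\Psi_a(u)^*\Psi_b(u)=\Phi_a(u-N/2)\Psi_b(u)=\delta_{ab}.
\]
This proves Proposition~\ref{P-VO}.\qed

\medskip
We record a consequence of (ii) and \eqref{kapas}. Let $W$ be a word of fixed length whose heights differ from $\Im u$ by at least $L\ge1$. Let $d_+$ and $d_-$ be the total degrees of its letters above and below $u$. Then
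\begin{equation}\label{far}
\begin{aligned}
\Phi(u)W&=\bigl(z+O(1/L)\bigr)W\Phi(u),\\
\Psi(u)W&=\bigl(\bar z+O(1/L)\bigr)W\Psi(u),
\end{aligned}
\qquad z=(-e^{i\pi/N})^{d_+-d_-}.
\end{equation}
The error terms are numerical matrices acting on the indices.

\section{Proof of the properties of the transfer matrices\label{S-TM}}

\subsection{Commutativity and zeros}

For imaginary $u$ and $X\in\cF$ we have
\[
\cT(u)X\Omega=\tau_u(X)\Omega,\qquad \tau_u(X)=\sum_a\Phi_a(u)X\Phi_a(u)^* .
\]
Similarly $\bar\cT(u)X\Omega=\bar\tau_u(X)\Omega$, with $\Psi$ in place of $\Phi$. In particular, $\cT(0)=U$ on $\cK_0$, and $\cT(u)\Omega=\bar\cT(u)\Omega=\Omega$ throughout $S$. The formula for $\cT(u)^*$ follows from Proposition~\ref{P-VO}(i). Hence $\cT(u)^*\Omega=\Omega$. So $\tau_u$ and $\bar\tau_u$ preserve $\omega$, and $\cT(u)$, $\bar\cT(u)$ are isometries for imaginary $u$.

The endomorphism defined by a Cuntz family does not change under a unitary linear change of the family. By the exchange relations, all the $\tau_u$ and $\bar\tau_v$ therefore commute. By continuation the transfer matrices commute for all arguments. They are thus normal, unitary on the boundary of $S$, and contractions inside. Moreover,
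\[
\langle\cT(u)Y\Omega,\Phi_a(u)X\Omega\rangle=\omega\bigl(\Phi_a(u)Y^*X\bigr)=\langle Y\Omega,\tilde\Phi_a(u-N)X\Omega\rangle ,
\]
and similarly for $\Psi$. This proves part (i) of Proposition~\ref{P-TM}.

The spectral theorem gives a spectral measure on holomorphic functions $B$ that are bounded by one inside $S$. By \eqref{gam}, the operators
\[
T_{ab}(u)=\Phi_a(u)\Phi_b(u)^*=\gamma_u(e^{(1)}_{ab})
\]
extend from imaginary $u$ to holomorphic functions in the disc $|u|<1/3$. The same holds for $\Psi_a(u)\Psi_b(u)^*$. Indeed, the exchange relation at $v=0$ is \eqref{coc} for the Cuntz family $\Psi(0)$, and nothing else was used in \eqref{gam}.

By the exchange relations, $\tau_u(s_a)$ and $\bar\tau_u(s_a)$ are holomorphic in this disc. Hence so are $\cT(u)X\Omega$ and $\bar\cT(u)X\Omega$, for every polynomial $X$ in $s_a$, $s_a^*$. Their Taylor coefficients are functions of $B$ applied to $X\Omega$. It follows that almost every $B$ extends holomorphically to the discs of radius $1/3$ around $0$ and $-N/2$. It is unimodular on the vertical diameters, so by reflection it has no zeros in these discs. By boosts the same holds around all boundary points of rational height. The canonical factorization of inner functions now gives \eqref{Bform}. This proves part (ii).

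\subsection{The fusion relation and the Hamiltonian}

Let $X$ be the tensor of the products $s_{a_1}\cdots s_{a_n}s^*_{b_1}\cdots s^*_{b_n}$, and let $l=\lfloor N/2\rfloor$. For imaginary $x_1,\dots,x_N$ put
\[
W=\cT(x_1)^*\cdots\cT(x_l)^*\;\Phi(x_1)\cdots\Phi(x_N)\,X\,\Phi(x_1)^*\cdots\Phi(x_N)^*\,\Omega .
\]
By \eqref{twist} we can replace $\cT(x_j)^*\Phi(x_j)$ with $\tilde\Phi(x_j-N)$ for $j\le l$. We can also replace $\Phi(x_j)^*$ with $\Psi(x_j-N/2)$ for $j\le l$, and with $\tilde\Psi(x_j-N/2)$ for $j>l$. Hence $W$ is holomorphic for $0<\Re x_j<N/2$ $(j\le l)$ and $-N/2<\Re x_j<0$ $(j>l)$.

Let $\mathcal R=\prod_{i<j}\sR_{ij}(x_j-x_i)$ be the matrix that reverses the order of the $\Phi(x_j)$. Let $\mathcal S$ be the product of $R$-matrices that moves $X$ to the left of them. Write $\tr$ for the contraction of the index of each $\Phi(x_j)$ with that of $\Phi(x_j)^*$. Then
\[
\tr\mathcal RW=\prod_{j>l}\cT(x_j)\,X\Omega,\qquad
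\tr\mathcal R\mathcal SW=\prod_{j\le l}\bar\cT(x_j-N/2)\,X\Omega .
\]
We continue these identities to $x_j=x-j$, where $N/2<\Re x<l+1$ and $\Im x\ne0$. Both matrices are regular there.

At this point $\mathcal R$ is a multiple of the rank one antisymmetrizer \cite[Section~1.6]{Mol07}. By the Yang--Baxter equation and $SU(N)$ invariance, the factor of $\mathcal S$ that belongs to one letter of $X$ acts on it as a scalar, the quantum determinant. The scalars for $s$ and $s^*$ are mutually inverse, as one sees by taking $\sum_as_as_a^*=1$ for $X$. Thus $\mathcal R\mathcal S=\mathcal R$, and the two right-hand sides coincide. This is the relation $\prod_jB(x-j)=1$ on $\cK_0$.

For local $X\in\cM$ we have $\cT(u)X\Omega=\gamma_u(\tau(X))\Omega$. The derivative at $u=0$ is $UHX\Omega$. So $HX\Omega=\frac{B'(0)}{B(0)}X\Omega$. If $X$ is supported on the sites $j>n$, this can be iterated $n$ times. By translation invariance, $H$ and $B'(0)/B(0)$ have the same moments in $\xi$. Local vectors are analytic for $H$, so the two spectral measures coincide. This proves Proposition~\ref{P-TM}.\qed

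\subsection{Eigenvalues at low energy}

Let $B$ be a function from the spectrum on $\cK_0$ that has no zeros with heights in $(-L,L)$, where $L\ge1$. We expand the logarithm of every factor in \eqref{Bform} and use $|\sin np\beta|\le n\sin p\beta$. For $|\Im u|\le L-1$ this gives
\begin{equation}\label{exp}
B(u)=e^{ipk+b_+(u)+b_-(u)},\qquad b_\pm(u)=\pm iE_\pm e^{\mp ipu}\bigl(1+O(e^{-p(L\mp\Im u)})\bigr).
\end{equation}
Here $b_\pm$ is a power series in $e^{\mp ipu}$ without constant term, and
\[
E_\pm=a_\pm+\sum_{\pm\lambda_j>0}2\sin(p\beta_j)\,e^{-p|\lambda_j|}.
\]
The fusion relation forces $k$ to be an integer. This is the index of $B$.

The zeros stay away from the boundary of $S$. Hence a zero of height $\lambda$ makes both $E$ and $B'(0)/B(0)$ at least $ce^{-p|\lambda|}$. If one of these two quantities is small, \eqref{exp} gives
\begin{equation}\label{low}
B(-N/4)=e^{ipk-E+O(E^2)},\qquad B'(0)/B(0)=pE+O(E^2).
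\end{equation}
Moreover, there is a constant $C_0$ such that on the range of $\Pi_k(\Lambda)$
\begin{equation}\label{bpm}
|b_\pm(u)|\le Ce^{-p(\Lambda\mp\Im u)},\qquad |\Im u|\le\Lambda-C_0 .
\end{equation}

\section{Proof of the upper bounds\label{S-up}}

We take $0\le k\le N/2$ and write $\Pi=\Pi_k(\Lambda)$. Negative $k$ are treated in the same way, with all heights reversed.

\subsection{A pair of vertex operators}

Let $[\,\cdot\,]$ denote the traceless part of a tensor with two indices. Define
\begin{equation}
\zeta(x,y)=\frac{[\Phi(x)\Psi(y)\Omega]}{\eta(x-y-N/2)}=-\frac{[\Psi(y)\Phi(x)\Omega]}{\eta(y-x-N/2)} .
\end{equation}
The two expressions agree on $S\times S$ by the exchange relation and \eqref{geq}. On $S'\times S'$ they are read as products of tilde operators. They agree there too, since they agree for $\Re x=\Re y=-N/2$. We use the first expression for $\Re x\ge\Re y$ and the second otherwise.

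Thus $\zeta$ is holomorphic for $-N<\Re x,\Re y<0$ and continuous up to the boundary. It satisfies $\zeta(0,-N/2)=\xi$ and
\begin{equation}\label{zb}
\|\zeta(x,y)\|\le C/\eta\bigl(i\Im(x-y)\bigr).
\end{equation}
By \eqref{twist},
\begin{equation}\label{zeq}
\begin{aligned}
\zeta(x,y)&=-\cT(x)\,\zeta(x-N,y),&&\Re x=0,\\
\zeta(x,y)&=-\bar\cT(y)\,\zeta(x,y-N),&&\Re y=0 .
\end{aligned}
\end{equation}

We solve these equations on the range of $\Pi$, for heights at most $\Lambda-C_0$ in modulus. Put
\[
\psi(x)=\frac{x-i\Lambda}N\,b_+(x)+\frac{x+i\Lambda}N\,b_-(x).
\]
Then $\psi(x)-\psi(x-N)=b_+(x)+b_-(x)$. By \eqref{bpm},
\[
|\psi(x)|\le C\bigl(1+\Lambda-|\Im x|\bigr)e^{-p(\Lambda-|\Im x|)}.
\]
Define $\bar\psi$ in the same way from $\bar B$. The function $e^{-\psi(x)-\bar\psi(y)}\Pi\zeta(x,y)$ satisfies \eqref{zeq} with the constants $e^{ipk}$, $e^{-ipk}$ in place of $\cT$, $\bar\cT$. Hence it has a Fourier expansion:
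\begin{equation}\label{modes}
\Pi\zeta(x,y)=e^{\psi(x)+\bar\psi(y)}\sum_{m,n\in\mathbb Z}c_{mn}\,e^{-ip(\alpha+m)x+ip(\alpha+n)y},\qquad \alpha=\frac12-\frac kN .
\end{equation}

We compute the vectors $c_{mn}$ by integrating at the heights $\pm(\Lambda-C_0)$ and use \eqref{zb}. This gives
\[
\|c_{mn}\|\le Ce^{-p(\Lambda-C_0)(|\alpha+m|+|\alpha+n|)}.
\]
If $m,n\ge0$, the heights of $x$ and $y$ are opposite, and the bound holds with an extra factor $1/\eta(2i\Lambda)$. By \eqref{gas},
\begin{equation}\label{etaL}
1/\eta(2i\Lambda)\sim c\,\eps^{1/N}\Lambda^{1/N^2}.
\end{equation}
For $(m,n)\ne(0,0)$ we have $|\alpha+m|+|\alpha+n|\ge1$. Therefore, for real $x,y\in[-N,0]$,
\begin{equation}\label{lead}
\Pi\zeta(x,y)=c_{00}\,e^{-ip\alpha(x-y)}+O(\eps),\qquad \|c_{00}\|\le C\eps^{1-(2k-1)/N}\Lambda^{1/N^2}.
\end{equation}
For $k=0$ the whole vector is $O(\eps)$. For $k=1$ we have obtained the upper bound of Proposition~\ref{P-W}. It remains to improve the bound for $k\ge2$, which occurs only if $N\ge4$.

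\subsection{The higher harmonics}

Let $2\le k\le N/2$. Fix a small $\delta>0$ and put $\Lambda_i=(1-i\delta)\Lambda$ for $0\le i\le4N$. Let $0\le d<k$, and now put $\alpha=\frac12-\frac{k-d}N$. Let $W$ be a word of length at most $N$ whose arguments are imaginary and at least $\Lambda_i$ in modulus. Let $d_\pm$ be its degrees above and below $0$. We consider two cases:
\[
\begin{array}{lllll}
\text{(a)}& F(x)=\Pi W\Psi(x)\Omega,& d_+-d_-=2d\pm1,& \varpi(\lambda)=1,& \gamma=1-\alpha\mp\frac1{2N};\\[4pt]
\text{(b)}& F(x)=\Pi W\Psi(0)\Phi(x)\Omega,& d_+-d_-=2d,& \varpi(\lambda)=\eta(i\lambda),& \gamma=\alpha .
\end{array}
\]
Put
\[
m_\pm=\eps^2+\sup\bigl\{\|F(i\lambda)\|/\varpi(\lambda):\ \Lambda_{i+2}\le\pm\lambda\le\Lambda_{i+1}\bigr\}.
\]
The next lemma is proved by a compactness argument of the three-annulus type, cf.~\cite{Sim83}.

\begin{lemma}\label{L-3}
For large $\Lambda$ and real $x\in[-N,0]$,
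\[
\|F(x)\|\le\eps^{-C\delta}\bigl(\eps^\gamma m_++\eps^{1-\gamma}m_-\bigr),
\]
where $C$ depends only on $N$.
\end{lemma}

\begin{proof}
By \eqref{twist} and the exchange relations, the values $F(i\lambda)$ and $F(i\lambda-N)$ differ by a unitary operator. The function $\ln\|F\|$ is subharmonic and bounded above in $-N\le\Re x\le0$. So it is bounded by the Poisson integral of $\ln\|F(i\lambda)\|$. Put
\[
w(\lambda)=m_+e^{p(\gamma-\delta)(\lambda-\Lambda)}+m_-e^{p(\gamma-1+\delta)(\lambda+\Lambda)}.
\]
Note that $|\ln w|=O(\Lambda)$ for $|\lambda|\le\Lambda$. Seen from a height at most $\Lambda_{i+2}$ in modulus, the heights beyond $\pm\Lambda_{i+1}$ have harmonic measure $O(e^{-c\Lambda})$. They are therefore negligible in the Poisson integrals below.

Consider the maximum of $\|F(i\lambda)\|/(\varpi(\lambda)w(\lambda))$ over $|\lambda|\le\Lambda_{i+1}$. If it is at most one, or if it is attained at $|\lambda|\ge\Lambda_{i+2}$, then it is at most $\eps^{-C\delta}$. In this case the lemma follows from the Poisson bound.

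Suppose instead that, along a sequence $\Lambda\to\infty$, the maximum exceeds one and is attained at $|\lambda_0|\le\Lambda_{i+2}$. The functions $F(x+i\lambda_0)/\|F(i\lambda_0)\|$ are locally bounded in the strip. The relation between their two boundary values continues them to a slightly wider strip, where they remain locally bounded. We pair them with unit vectors of $\cK$ that norm their largest component at $x=0$, and pass to a subsequence. The limit $F_\infty$ is a non-zero holomorphic function with values in a finite-dimensional space. After division by the limit of $\varpi(\lambda+\lambda_0)/\varpi(\lambda_0)$, its norm at the height $\lambda$ is
\begin{equation}\label{gap}
O\bigl(e^{p(\gamma-\delta)\lambda}\bigr)\quad(\lambda\to+\infty),\qquad O\bigl(e^{p(\gamma-1+\delta)\lambda}\bigr)\quad(\lambda\to-\infty).
\end{equation}
An entire function $G$ with $G(x-N)=e^{2\pi i\gamma}G(x)$ is a series in the exponentials $e^{-ip(\gamma+n)x}$. If it obeys \eqref{gap}, even up to powers of $|\lambda|$, then all its coefficients vanish. We show that $F_\infty$ reduces to such functions, which is a contradiction.

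In case (a), equations \eqref{twist}, \eqref{far} and \eqref{bpm} give $F_\infty(x-N)=e^{2\pi i\gamma}F_\infty(x)$ directly. In case (b) they give
\[
F(x-N)=e^{-ip(k-d)}\bigl(1+o(1)\bigr)\bar\sR(x)F(x).
\]
If $\lambda_0\to\pm\infty$, then $\bar\sR\to-e^{\pm i\pi/N}$ and the limit of the ratio of the $\varpi$'s is $e^{\pm p\lambda/(2N)}$. We take $G(x)=e^{\pm ipx/(2N)}F_\infty(x)$.

If $\lambda_0$ stays bounded in case (b), we undo the shift by $i\lambda_0$. By \eqref{geq}, the two functions
\[
\frac{[F_\infty(x)]}{\eta(x+N/2)},\qquad \frac{\tr F_\infty(x)}{(x+N/2)\,\eta(x+N/2)}
\]
have the multiplier $e^{2\pi i\gamma}$. Here the trace is taken over the indices of the last two letters. It remains to see that the second function has no pole at $x=-N/2$. We have $\tr F(-N/2)=\Pi W\Omega$. On the other hand, by \eqref{far},
\[
\bar\cT(0)\Pi W\Omega=\Pi\sum_a\Psi_a(0)W\Phi_a(-N/2)\Omega=e^{-ipd}\tr F(-N/2)+o\bigl(\|F(-N/2)\|\bigr).
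\]
On the range of $\Pi$ the operator $\bar\cT(0)$ tends to $e^{-ipk}\ne e^{-ipd}$. Hence $\tr F_\infty(-N/2)=0$.
\end{proof}

Let $q_d$ be the supremum of $\|\Pi W\Omega\|$ over the words with imaginary arguments that consist of $d$ letters $\Phi$ at heights $\ge\Lambda_{4d}$ and $d$ letters $\Psi$ at heights $\le-\Lambda_{4d}$. The order of the letters does not matter, because the exchange matrices are unitary. For such a word $\Pi W\Omega=\tr F(-N/2)$, with $F$ as in case (b).

We apply case (b) with $i=4d$. It moves the new letter $\Phi$ up or down. We then apply case (a) with $i=4d+2$ to the remaining letter $\Psi(0)$. Up to factors $\eps^{-C\delta}$ we obtain
\[
q_d\le\eps^{\alpha+\frac1{2N}}\Bigl(\eps^{1-\alpha-\frac1{2N}}+\eps^{\alpha+\frac1{2N}}q_{d+1}\Bigr)
+\eps^{1-\alpha+\frac1{2N}}\Bigl(\eps^{1-\alpha+\frac1{2N}}+\eps^{\alpha-\frac1{2N}}\Bigr).
\]
Since $0\le\alpha<1/2$, this gives
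\[
q_d\le\eps^{-C\delta}\bigl(\eps+\eps^{1-(2(k-d)-1)/N}q_{d+1}\bigr).
\]
For $d=0$ the same right-hand side bounds $\|F(0)\|$, and hence $\|\Pi\zeta(0,0)\|$. Now $q_k\le C$ and
\[
\sum_{j=1}^k\Bigl(1-\frac{2j-1}N\Bigr)=\frac{k(N-k)}N\ge1 .
\]
Together with \eqref{lead} we conclude that
\begin{equation}\label{other}
\|\Pi_k(\Lambda)\zeta(x,y)\|=O(\eps^{1-\delta}),\qquad k\ne\pm1,\quad x,y\in[-N,0],
\end{equation}
for every $\delta>0$. This proves the second assertion of Proposition~\ref{P-W}.

\section{Proof of the asymptotics of the low-energy weight\label{S-lim}}

Now $k=1$ and $\alpha=1/2-1/N$. Put
\[
\xi_\lambda=[\Phi(i\lambda)\Psi(-i\lambda)\Omega],\qquad m(\Lambda)=\eps^{-2\alpha}\,\eta(2i\Lambda)\,\|c_{00}\|.
\]
The function $m$ is bounded. By \eqref{etaL} and \eqref{lead}, we have to show that it has a positive limit.

Fix $K>C_0+1$ and evaluate \eqref{modes} at $x=-y=i(\Lambda-K)$. The terms with a negative index contribute $O(\eps)$, with a constant that depends on $K$. The terms with non-negative indices $(m,n)\ne(0,0)$ contribute $O(e^{-p(2\alpha+1)K})/\eta(2i\Lambda)$. The prefactor is $1+O(Ke^{-pK})$. Multiplying by $\eta(x-y-N/2)$ and using \eqref{gas}, we get
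\begin{equation}\label{match}
\|\Pi_1(\Lambda)\xi_{\Lambda-K}\|=e^{-2hpK}\bigl(m(\Lambda)+O(Ke^{-pK})\bigr)+o(1),\qquad\Lambda\to\infty .
\end{equation}
We shall find the limit of the left-hand side. In this limit the two letters of $\xi_\lambda$ become independent, so we first study one of them.

\subsection{One vertex operator}

Define a matrix of measures by $\rho_{ab}=\langle\Phi_b(0)\Omega,\Pi(\cdot)\Phi_a(0)\Omega\rangle$, and define $\bar\rho_{ab}$ in the same way from $\Psi(0)$. Call a function \eqref{Bform} \emph{finite} if $a_\pm=0$ and it has finitely many zeros. For finite $B$ put
\[
\cE_\pm(B)=\sum_j2\sin(p\beta_j)e^{\mp p\lambda_j}=-\lim_{K\to\infty}e^{pK}\ln|B(-N/4\mp iK)| .
\]

\begin{lemma}\label{L-one}
The measure $\tr\rho$ is carried by finite functions, and $\tr\rho\{\cE_\pm\le t\}\ge ct^{2h}$ for $0<t<1$. The same holds for $\tr\bar\rho$.
\end{lemma}

\begin{proof}
We treat $\rho$. For $\bar\rho$ one replaces $\Phi$, $B$ by $\Psi$, $\bar B$, which does not change $\cE_\pm$.

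Write $B(i\lambda)=e^{i\phi(\lambda)}$. The function $\phi$ increases; let $\Delta\phi$ be its total increase. Each zero contributes at least $\pi/N$ to $\Delta\phi$, and a non-zero $a_\pm$ makes it infinite. We estimate the mean value of $\Delta\phi$. The exchange relation gives
\[
\kappa(u)\,\cT(u)s_a\Omega=u\,s_a\Omega+\sum_cs_cT_{ac}(u)\Omega .
\]
Using boost invariance we find, for imaginary $v$ and $u$ near $v$,
\[
\int\overline{B(v)}B(u)\,d\tr\rho=\frac{-Nuv+u-v+J(u-v)}{\kappa(u)\kappa(-v)},\qquad J(u)=\sum_{a,c}\omega\bigl(T_{ca}(0)T_{ac}(u)\bigr).
\]
By \eqref{gam}, $J(u)=N+u\bigl(1-N\omega(P_1)\bigr)+O(u^2)$. We differentiate at $u=v=i\lambda$ from inside $S$ and apply Fatou's lemma:
\[
\frac1N\int\phi'(\lambda)\,d\tr\rho\le\frac{2/N-\omega(P_1)}{1+\lambda^2}-\Re\frac{\kappa'(i\lambda)}{\kappa(i\lambda)} .
\]
Integration over $\lambda$, with \eqref{karg}, gives
\begin{equation}\label{mean}
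\frac1N\int\Delta\phi\;d\tr\rho\le\pi\bigl(1-\omega(P_1)\bigr)\le2\pi .
\end{equation}
For $\bar\rho$, the role of $P_1$ is played by the permutation built from $\Psi(0)$, which is also unitary. In particular, $B$ is finite almost everywhere.

By \eqref{far}, $\phi(\pm\infty)=\pm2\pi h$ modulo $2\pi$. So $\Delta\phi$ is either $4\pi h$ or at least $4\pi h+2\pi$. The measure $\tr\rho$ has mass $N$, so by \eqref{mean} the first case has positive measure. Choose $R\ge1$ such that the set
\[
\mathcal B=\{B:\ \Delta\phi=4\pi h,\quad \sup\phi'\le R,\quad \cE_\pm\le R\}
\]
has positive measure. On $\mathcal B$ we normalize $\phi$ so that $|\phi|\le2\pi h$. For $-N<\Re x<0$ put
\[
\varphi(x)=\frac1{2iN}\int_{\mathbb R}\phi(\mu)\Bigl(\cot\frac{\pi(x-i\mu)}N-i\tanh\frac{\pi\mu}N\Bigr)d\mu .
\]
This function is continuous up to the boundary, and
\[
\varphi(i\lambda)-\varphi(i\lambda-N)=i\phi(\lambda),\qquad \varphi(x)=-\frac1N\int_0^{\Im x}\phi(\mu)\,d\mu+O(R).
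\]
In particular, $\Re\varphi(x)\ge-hp|\Im x|-C$.

By \eqref{twist}, the vector $e^{-\varphi(x)}\Pi(\mathcal B)\Phi(x)\Omega$ is $N$-periodic and entire. It is $O(e^{hp|\Im x|})$, hence constant. Therefore
\[
\|\Pi(\mathcal B)\Phi(\mp iK)\Omega\|\ge ce^{-hpK},\qquad K\ge0 .
\]
The boost that takes $\Phi(\mp iK)$ to $\Phi(0)$ multiplies $\cE_\pm$ by $e^{-pK}$. Thus $\tr\rho\{\cE_\pm\le Re^{-pK}\}\ge c^2e^{-2hpK}$.
\end{proof}

\subsection{Two distant vertex operators}

Let $\mu_\lambda=\|\Pi(\cdot)\xi_\lambda\|^2$.

\begin{lemma}\label{L-two}
As $\lambda\to\infty$, the image of $\mu_\lambda$ under $B\mapsto e^{p\lambda}E(B)$ converges weakly to a measure $\nu$ on $[0,\infty)$. It satisfies $\nu[0,t]\ge ct^{4h}$ for $0<t<1$.
\end{lemma}

\begin{proof}
Let $Y$ be a word of degree zero. By \eqref{far}, a weak limit point of $\sigma_\lambda(Y)$ commutes with all the $s_a$. It is thus a $\tau$-invariant element of $\cM$. By \eqref{erg}, $\sigma_\lambda(Y)\to\omega(Y)$ weakly.

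Let $\mathcal P$ and $\mathcal P'$ be products of factors $\cT(u)\bar\cT(u')$ with imaginary $u,u'$. They act on $\cF$ as endomorphisms, which we denote by the same letters. By \eqref{far}, each of them fixes a distant word up to a small error. Hence
\[
\sigma_\lambda(\mathcal P)\sigma_{-\lambda}(\mathcal P')\,\Phi_a(i\lambda)\Psi_b(-i\lambda)\Omega
=\sigma_\lambda\bigl(\mathcal P\Phi_a(0)\bigr)\,\sigma_{-\lambda}\bigl(\mathcal P'\Psi_b(0)\bigr)\Omega+O(1/\lambda).
\]
Take the scalar product with $\Phi_{a'}(i\lambda)\Psi_{b'}(-i\lambda)\Omega$ and use the previous remark for $Y=\Phi_{a'}(0)^*\,\mathcal P\Phi_a(0)$. The limit is
\[
\int\mathcal P\,d\rho_{aa'}\int\mathcal P'\,d\bar\rho_{bb'} .
\]
By the Poisson formula this extends to arguments inside $S$. Now $|B(u)|^2=B(u)\bar B(-\bar u-N/2)$. So, under $\mu_\lambda$, the finite-dimensional distributions of $(|B(\cdot+i\lambda)|,|B(\cdot-i\lambda)|)$ converge to those of a pair $(|B_1|,|B_2|)$ under the measure
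\begin{equation}\label{prod}
\tr\rho\otimes\tr\bar\rho-\frac1N\sum_{a,a'}\rho_{aa'}\otimes\bar\rho_{aa'}\ \ge\ \Bigl(1-\frac1N\Bigr)\tr\rho\otimes\tr\bar\rho .
\end{equation}
The inequality holds because $\rho$ and $\bar\rho$ are positive semidefinite matrices.

Next we exclude zeros at intermediate heights. Let $u$ lie on either boundary line of $S$, with $|\Im u|\le\lambda-1$. By \eqref{far},
\begin{equation}\label{phase}
\|(\cT(u)-e^{ip})\xi_\lambda\|\le C/(\lambda-|\Im u|).
\end{equation}
For an inner function, $1-|B(v)|^2$ is the variance of its boundary values with respect to harmonic measure. It is thus at most the Poisson integral of $|B-e^{ip}|^2$. Hence
\[
\int\bigl(1-|B(-N/4+iy)|^2\bigr)\,d\mu_\lambda\le C(\lambda-|y|)^{-2},\qquad |y|\le\lambda-1 .
\]
A zero within distance one of the height $y$ makes the integrand at least $c$. We integrate over $y$. It follows that, outside a set of measure $O(1/K)$, $B$ has no zeros with heights in $(-\lambda+K/2,\lambda-K/2)$.

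For such $B$, large $K$ and large $\lambda$, expansion \eqref{exp} gives
\[
e^{p\lambda}E=\bigl(1+O(e^{-pK/2})\bigr)\sum_\pm\Bigl(-e^{pK}\ln\bigl|B\bigl(-N/4\pm i(\lambda-K)\bigr)\bigr|\Bigr).
\]
Let first $\lambda\to\infty$ and then $K\to\infty$. We conclude that $e^{p\lambda}E$ converges in distribution to $\cE_+(B_1)+\cE_-(B_2)$ under the measure \eqref{prod}. The lower bound follows from \eqref{prod} and Lemma~\ref{L-one}.
\end{proof}

By \eqref{phase} at $u=0$, the indices other than $1$ carry vanishing weight in $\xi_\lambda$. Hence, if $e^{-pK}$ is not an atom of $\nu$,
\[
\|\Pi_1(\Lambda)\xi_{\Lambda-K}\|^2\to\nu[0,e^{-pK}] .
\]
By \eqref{match}, all limit points of $m(\Lambda)$ lie within $O(Ke^{-pK})$ of the number $e^{2hpK}\nu[0,e^{-pK}]^{1/2}$. By Lemma~\ref{L-two} this number is at least $c$. Letting $K\to\infty$, we see that $m(\Lambda)$ has a positive limit. The case $k=-1$ follows by reversing the heights. This proves Proposition~\ref{P-W}.\qed

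\section{Proof of the main theorem\label{S-fin}}

Put $A=\Gamma(3-2/N)\sum_kA_k$, where the sum is over the distinct residues among $k=\pm1$. Formula \eqref{mainD} follows from Propositions~\ref{P-TM}(iii) and \ref{P-W}, the second relation in \eqref{low}, and the Abelian theorem for Laplace transforms.

To obtain \eqref{mainC} we replace the translation by a contraction. By boost invariance,
\[
C(r)=\langle\zeta(u,u-N/2),\cT(u)^r\zeta(u,u-N/2)\rangle
\]
for every imaginary $u$. Using \eqref{zeq} we write this as
\[
C(r)=-\bigl\langle\zeta(-\bar u-N,-\bar u-N/2),\ \cT(u)^{r-1}\zeta(u,u-N/2)\bigr\rangle .
\]
The right-hand side is holomorphic inside $S$ and constant on the imaginary axis. So we may set $u=-N/4$:
\begin{equation}
C(r)=-\bigl\langle\zeta(-3N/4,-N/4),\ \cT(-N/4)^{r-1}\zeta(-N/4,-3N/4)\bigr\rangle .
\end{equation}

Take $\eps=(\ln r)^2/r$. The part of the spectrum with $E>\eps$ contributes $O(e^{-(\ln r)^2})$. The indices $k\ne\pm1$ contribute $O(\eps^{2-\delta})$, by \eqref{other}. For $k=1$, formula \eqref{lead} gives
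\[
\Pi\zeta(-N/4,-3N/4)=\Pi\xi+O(\eps),\qquad \Pi\zeta(-3N/4,-N/4)=-e^{-ip}\,\Pi\xi+O(\eps).
\]
For $k=-1$ the same holds with $e^{ip}$ in place of $e^{-ip}$. By \eqref{low}, on these subspaces
\[
B(-N/4)^{r-1}=e^{ipk(r-1)}e^{-rE}\bigl(1+o(1)\bigr).
\]
Therefore
\[
C(r)=\sum_ke^{ipkr}\,\|e^{-rE/2}\Pi_k(\Lambda)\xi\|^2\bigl(1+o(1)\bigr)+o(r^{-2+2/N}),
\]
with the sum again over the distinct residues among $\pm1$. Proposition~\ref{P-W} and the Abelian theorem give
\[
C(r)=\frac{(\ln r)^{2/N^2}}{r^{2-2/N}}\Bigl(\Gamma(3-2/N)\sum_kA_ke^{ipkr}+o(1)\Bigr).
\]
For $N=2$ this is \eqref{mainC}. For $N\ge3$ the reality of $C(r)$ forces $A_1=A_{-1}$, and \eqref{mainC} follows.

We have proved the theorem for ergodic ground states. The constants in the upper bounds of Sections~\ref{S-TM} and \ref{S-up} do not depend on the state; in the proof of Lemma~\ref{L-3} the state may vary along the sequence. The functions $C(r)$ and $D(t)$ are affine in $\omega$. Dominated convergence over the ergodic decomposition therefore proves the theorem for every ground state.\qed

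\section*{Conclusion}

We have determined the leading asymptotics of the two-point function of the $SU(N)$ chain, including the logarithmic factor. Both exponents come from the growth of the function $\eta$ in \eqref{etaL}. The highest coefficient of \cite{BPRS12} does not enter. Its complexity is therefore no obstacle to the large-distance problem in this model.

The amplitude $A$ was obtained as a limit. For $N=2$ the prediction of \cite{Aff98,Luk98} reads $A=6(2\pi)^{-3/2}$ in our normalization, and we have not proved this value. We have also not treated subleading terms, external fields or real time. The argument does not use uniqueness of the ground state.

\appendix

\section{Properties of $\kappa$, $g$ and $\eta$\label{A-fun}}

The function $\kappa$ is holomorphic and has no zeros in $-N<\Re u<1$. The functional equation of $\Gamma$ gives $\kappa(0)=1$ and
\begin{equation}\label{kap}
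\kappa(u)\kappa(-u)=1-u^2,\qquad \kappa(u)\kappa(-u-N)=-u(u+N).
\end{equation}
Its derivative at zero is
\begin{equation}\label{e0}
e_0=1-2\int_0^\infty\frac{e^{-k}-e^{-Nk}}{1-e^{-Nk}}\,dk .
\end{equation}
By Stirling's formula, uniformly in vertical strips,
\begin{equation}\label{kapas}
\kappa(u)=-u\,e^{\pm i\pi/N}\bigl(1+O(1/u)\bigr),\qquad \Im u\to\pm\infty .
\end{equation}
Following the argument continuously along the imaginary axis, we also get
\begin{equation}\label{karg}
\int_{\mathbb R}\Re\frac{\kappa'(i\lambda)}{\kappa(i\lambda)}\,d\lambda=-\pi+\frac{2\pi}N .
\end{equation}

The function $g$ is even, holomorphic and free of zeros for $|\Re u|<N+1$. Malmst\'en's integral for $\ln\Gamma$ gives
\[
\ln\frac{v+N/2}{\kappa(v-N/2)}=\int_0^\infty\frac{(e^{-k}-e^{-Nk})\sinh kv}{k\sinh(Nk/2)}\,dk .
\]
Comparing with \eqref{gdef}, we obtain
\begin{equation}\label{geq}
\frac{g(u+N)}{g(u)}=\frac{u+N}{\kappa(u)},\qquad \frac{\eta(u+N)}{\eta(u)}=-\frac u{\kappa(u)} .
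\end{equation}

The weight that multiplies $\cosh ku-1$ in \eqref{gdef} equals
\[
\frac{2(N-1)}{N^2k^2}-\Bigl(1-\frac1{N^2}\Bigr)\frac{e^{-k}}k+\text{an integrable function}.
\]
The first two terms can be integrated explicitly against $\cos k\lambda-1$. The remaining contributions have limits, by the Riemann--Lebesgue lemma. Thus, for $|\Re u|\le N/2$ and $\lambda=|\Im u|\to\infty$,
\begin{equation}\label{gas}
|g(u)|\sim c\,\lambda^{1-1/N^2}e^{-hp\lambda},\qquad |\eta(u)|\sim c'\,\lambda^{-1/N^2}e^{p\lambda/(2N)},
\end{equation}
with constants that do not depend on $\Re u$.

\section{Ground state energy\label{A-en}}

We show that some translation-invariant state has $\omega(P_1)=e_0$. The value is Sutherland's \cite{Sut75}. We find the Bethe roots by minimization, in the spirit of \cite{YY66}.

Let $L=Nn$ and $M_\nu=(N-\nu)n$. Let $\varrho_\nu$, $1\le\nu<N$, be the positive density with Fourier transform $\sinh\frac{(N-\nu)k}2/\sinh\frac{Nk}2$. Its mass is $M_\nu/L$. For real numbers $x^\nu_j$, $1\le j\le M_\nu$, put
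\[
G_\nu(x)=\frac1L\#\{j:x^\nu_j\le x\}-\int_{-\infty}^x\varrho_\nu .
\]
Let $\mathsf C$ be the convolution operator with the matrix symbol
\[
(1+e^{-|k|})\,\delta_{\mu\nu}-e^{-|k|/2}\,\delta_{|\mu-\nu|,1}.
\]
It satisfies $\sin^2(\pi/N)\le\mathsf C\le4$, and $(\mathsf C\varrho)_\nu$ has Fourier transform $\delta_{\nu1}e^{-|k|/2}$.

The function $\langle G,\mathsf CG\rangle_{L^2}$ of the points $x^\nu_j$ is continuous and coercive, so it has a minimum. Placing the points at quantiles of the $\varrho_\nu$ shows that the minimum tends to zero as $L\to\infty$. Hence $\|G\|_{L^2}\to0$ for the minimizers.

Let $x$ be a point of level $\nu$ in a minimizer. Moving it slightly to the right and to the left gives
\[
(\mathsf CG)_\nu(x+0)\le\frac1{2L},\qquad (\mathsf CG)_\nu(x-0)\ge-\frac1{2L}.
\]
The jump of $(\mathsf CG)_\nu$ at $x$ is the multiplicity of $x$ divided by $L$. So the points of each level are distinct, and the two one-sided values add up to zero. With the points in increasing order this reads
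\[
2\sum_y\arctan2(x^\nu_j-y)-2\sum_l\arctan(x^\nu_j-x^\nu_l)=\pi(2j-1-M_\nu).
\]
Here $y$ runs over the levels $\nu\pm1$, and level $0$ consists of $L$ points at the origin. Exponentiating, we obtain the nested Bethe equations
\[
\prod_y\frac{x^\nu_j-y+i/2}{x^\nu_j-y-i/2}=\prod_{l\ne j}\frac{x^\nu_j-x^\nu_l+i}{x^\nu_j-x^\nu_l-i}.
\]

We now use two published results. A solution with distinct roots at each level, and with no vanishing or singular factor in these equations, determines an $N$-dimensional space of polynomials whose discrete Wronskian is the $L$-th power of a linear function \cite{MV03}. Every such space corresponds to a joint eigenvector of the transfer matrices of the homogeneous periodic chain of $L$ sites, with the eigenvalues given by the Bethe ansatz \cite[Section~6]{MTV14}. Our roots are real, so these results apply.

The energy per site of this eigenvector is
\[
1-\frac1L\sum_j\frac1{(x^1_j)^2+1/4}\ \longrightarrow\ 1-\int_{\mathbb R}\frac{\varrho_1(x)\,dx}{x^2+1/4}=e_0 .
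\]
The convergence follows from $\|G_1\|_{L^2}\to0$, and the last equality is \eqref{e0}. Any limit point of the translation averages of these eigenvectors is the required state.

\end{document}
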